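# Quantum K-invariants of an elliptic curve, Hurwitz spaces and quasimodular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the quantum K-invariants of an elliptic curve $E$ depend on the degree. In every genus $g$, their generating series are quasimodular forms for $\Gamma_0(\operatorname{lcm}(1,\dots,g))$, and this level is optimal. As $g$ varies, they span exactly the ring generated by the Eisenstein series in all powers $q^r$. Quasimodularity extends to all products $Y\times E$. We also prove a non-virtual counterpart: the $\chi_y$-genera and arithmetic genera of Hurwitz spaces of covers of $E$ are the coefficients of quasimodular forms.

## 1. Introduction

### 1.1. Generating series of quantum K-invariants and quasimodular forms

Let $E$ be a complex elliptic curve and fix $g,n\ge1$. The quantum K-invariants of $E$ are virtual holomorphic Euler characteristics on the spaces of stable maps $\overline{\mathcal M}_{g,n}(E,d)$. We write $K_d(\alpha)$ for the invariant with insertion $\alpha$ (see Definition 2.4).

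We prove that their generating series is a finite sum

$$\sum_{d\ge0}K_d(\alpha)\,q^d=\sum f_1(q^{r_1})\cdots f_k(q^{r_k}),\qquad r_1+\dots+r_k\le g, \tag{1.1}$$

where the $f_i$ are quasimodular forms of level one (see Theorem 4.1). In particular, finitely many degrees determine the invariants in all degrees. We also find the exact level, and the ring spanned by all these series (see Theorem 4.4).

The model for Equation (1.1) is the quasimodularity of Hurwitz numbers of $E$. It was found by Dijkgraaf by means of Feynman integrals [Dij], proved by Kaneko and Zagier [KZ], and extended to arbitrary ramification by Eskin and Okounkov [EO]. Okounkov and Pandharipande proved it for stationary Gromov–Witten invariants [OPa], and Oberdieck and Pixton for Gromov–Witten classes [OPi1]. Extensions to elliptic fibrations and to families of abelian varieties are studied in [OPi2, Ob].

All these statements are cohomological. To our knowledge, it was not known whether quasimodularity survives in quantum K-theory in higher genus. It does, but at no fixed level.

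### 1.2. Hodge theory of Hurwitz spaces

The same question can be asked without virtual classes. Let $H_d$ be the Hurwitz space of connected degree $d$ covers of $E$ with prescribed ramification, whose branch points sum to zero. Hurwitz numbers see only the degree of $H_d$ over the configuration space, or equivalently its topological Euler characteristic. We refine this to Hirzebruch's $\chi_y$-genus (see Theorem 5.2):

$$\sum_{d\ge1}\chi_y(H_d)\,q^d\ \text{ is a polynomial in $y$ with quasimodular coefficients.} \tag{1.2}$$

Up to sign, the top coefficient is the series of the birational invariants $\chi(\mathcal O)$ of smooth compactifications of the $H_d$. In genus two, such invariants can be computed from Kani's description by modular curves [Kan]. Statement (1.2) holds in every genus and for every ramification type.

### 1.3. Automorphisms, quotient curves and Riemann–Roch

Quantum K-theory was introduced by Givental and Lee, see [Lee]. Most computations concern genus zero. Lee and Qu treated a point in genus one [LQ], and Chou, Herr and Lee reduced higher genus invariants to genus zero invariants of an auxiliary stack [CHL].

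Our proofs start from Kawasaki's Riemann–Roch formula, which has one term for each type of automorphism. Applying it to stable maps and passing to quotient curves, which raises the Novikov variable to a power, is an idea of Givental and Tonita [GT]. Givental developed it in all genera [Giv]. For the target $E$ we give a direct argument, and a genus inequality for quotient curves (Lemma 3.2) controls the level.

For Hurwitz spaces, the monodromy around the boundary has order bounded independently of $d$. All the $H_d$ therefore extend to étale covers of one orbifold, and Riemann–Roch reduces (1.2) to counting the covers fixed by certain braids. This count uses cyclic quotients, as does Mednykh's enumeration of covers up to isomorphism [Med].

### 1.4. Overview of the results

| Space | Cohomological invariants (known) | K-theoretic invariants (this paper) |
|---|---|---|
| Stable maps to $E$ | Gromov–Witten classes: level 1 | Quantum K-invariants: level exactly $\operatorname{lcm}(1,\dots,g)$ |
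| Stable maps to $Y\times E$ | Gromov–Witten classes: level 1 | Quantum K-invariants: level dividing $\operatorname{lcm}(1,\dots,g)$ |
| Hurwitz spaces of $E$ | Hurwitz numbers: level 1 | $\chi_y$-genera: level dividing $\operatorname{lcm}(1,\dots,4g-4)$ |

### 1.5. Further generalization and limitations

Our results concern Euler characteristics against arbitrary insertions. We make no claim about identities in algebraic K-groups. The curve $E$ is fixed, and we do not treat fibrations with singular fibers. The constants in (1.1) involve integrals of Todd classes over loci of curves with automorphisms, for which we have no closed formula. We have not tried to optimize the level in (1.2).

### 1.6. Organization of this paper

Section 2 collects definitions and the results we quote. Section 3 computes virtual classes of maps from quotient curves. Equation (1.1) and its optimality are proved in Section 4, and Hurwitz spaces are treated in Section 5.

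## 2. Quantum K-invariants of $E$ and their cohomological counterparts

### 2.1. Quasimodular forms

Let $\sigma_k(d)=\sum_{m\mid d}m^k$, with $\sigma_k(d)=0$ for $d\notin\mathbb Z$. For even $k\geq 2$ put

$$G_k(q)=-\frac{B_k}{2k}+\sum_{d\ge1}\sigma_{k-1}(d)q^d.$$

The ring $\mathrm{QMod}=\mathbb Q[G_2,G_4,G_6]$ is graded by weight and stable under $q\,d/dq$. A *quasimodular form for $\Gamma_0(N)$* is a polynomial in $G_2$ whose coefficients are modular forms for $\Gamma_0(N)$. We always allow mixed weight. If $f\in\mathrm{QMod}$, then $f(q^r)$ is quasimodular for $\Gamma_0(r)$, of the same weight.

**Definition 2.1.** Let $\mathcal Q_m\subset\mathbb Q[[q]]$ be the ring generated by all $f(q^r)$ with $f\in\mathrm{QMod}$ and $r\le m$. Let $\mathcal Q=\bigcup_m\mathcal Q_m$.

A rational power series in the complex span of some rational series lies in their rational span. We may therefore use complex coefficients in all proofs.

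### 2.2. Gromov–Witten classes and Hurwitz numbers

Write $\mathcal M=\overline{\mathcal M}_{g,n}$ and $\mathcal M_d=\overline{\mathcal M}_{g,n}(E,d)$, where $g,n\ge1$. A map to $E$ contracts every rational component, so the source of a stable map is a stable curve. Thus $\pi:\mathcal M_d\to\mathcal M$ is the space of degree $d$ morphisms from the universal curve to $E$. It is a closed substack of a projective bundle over $\mathcal M$.

Since $T_E$ is trivial, the virtual tangent bundle is

$$T^{\mathrm{vir}}=\pi^*(T_{\mathcal M}+\mathcal O-\mathbb E^\vee), \tag{2.1}$$

where $\mathbb E$ is the Hodge bundle. For $\gamma_i\in H^*(E)$, set

$$\mathsf C_g(\gamma_1,\dots,\gamma_n)=\sum_{d\ge0}\pi_*\Big([\mathcal M_d]^{\mathrm{vir}}\cap\prod_i\operatorname{ev}_i^*\gamma_i\Big)q^d.$$

Below, $\deg$ denotes real cohomological degree.

**Theorem 2.2** ([OPi1, Theorem 2 and Corollary 1]). *For homogeneous $\gamma_i$, the series $\mathsf C_g(\gamma_1,\dots,\gamma_n)$ lies in $H^*(\mathcal M)\otimes\mathrm{QMod}$ and has weight $2g-2+\sum_i\deg\gamma_i$.*

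The series $A_h=\int_{\overline{\mathcal M}_{h,1}}\mathsf C_h(\mathrm{pt})\,\psi^{2h-2}$ are given by [OPa, Section 5]:

$$1+\sum_{h\ge1}A_h\,t^{2h}=\exp\Big(\sum_{k\ge1}\frac{2G_{2k}}{(2k)!}\,t^{2k}\Big). \tag{2.2}$$

In particular $A_1=G_2$, and $A_1,A_2,A_3$ generate $\mathrm{QMod}$.

Let $\nu=(\nu^1,\dots,\nu^k)$ be partitions, possibly empty, with all parts at least $2$. Let $N_d(\nu)$ count connected degree $d$ covers of $E$ with profiles $(\nu^j,1,\dots,1)$ over $k$ fixed points and no other ramification. Each cover has weight $1/|\mathrm{Aut}|$.

**Theorem 2.3** ([EO], see also [GM]). *If some $\nu^j$ is nonempty, then $\sum_{d\geq1} N_d(\nu)q^d\in\mathrm{QMod}$.*

If all $\nu^j$ are empty, then $N_d(\nu)=\sigma_1(d)/d$.

### 2.3. Quantum K-invariants and Riemann–Roch

**Definition 2.4.** Let $\rho=(\pi,\operatorname{ev}_1,\dots,\operatorname{ev}_n):\mathcal M_d\to\mathcal M\times E^n$. For $\alpha\in K^0(\mathcal M\times E^n)$, the *quantum K-invariant* is

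$$K_d(\alpha)=\chi(\mathcal M_d,\mathcal O^{\mathrm{vir}}\otimes\rho^*\alpha).$$

The cotangent lines $L_i$ are pulled back from $\mathcal M$, so this includes all descendant invariants of [Lee]. By (2.1), it also includes insertions of arbitrary Schur functors of $T^{\mathrm{vir}}$ and its dual.

The inertia stack $I\mathcal X$ of a Deligne–Mumford stack $\mathcal X$ parametrizes objects together with an automorphism. On $I\mathcal X$, a vector bundle $V$ on $\mathcal X$ splits into eigenbundles $V_\zeta$. Put

$$V^{\mathrm{fix}}=V_1,\qquad V^{\mathrm{mov}}=\bigoplus_{\zeta\ne1}V_\zeta,\qquad \widetilde{\operatorname{ch}}(V)=\sum_\zeta\zeta\operatorname{ch}(V_\zeta).$$

**Theorem 2.5.** *Let $\mathcal Y$ be a smooth proper Deligne–Mumford quotient stack over $\mathbb C$.*

1. ([Kaw, Toë, Ton]) *Let $\mathcal X\subset\mathcal Y$ be a closed substack with a perfect obstruction theory and virtual tangent bundle $T$. Equip $I\mathcal X$ with the fixed part of the obstruction theory. Then*
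$$\chi(\mathcal X,\mathcal O^{\mathrm{vir}}\otimes V)=\int_{[I\mathcal X]^{\mathrm{vir}}}\widetilde{\operatorname{ch}}(V)\,\Theta(T),\qquad \Theta(T)=\frac{\operatorname{td}(T^{\mathrm{fix}})}{\widetilde{\operatorname{ch}}\big(\Lambda_{-1}(T^{\mathrm{mov}})^\vee\big)}.$$
2. ([Toë], see also [Edi]) *The map $\widetilde{\operatorname{ch}}:K^0(\mathcal Y)\otimes\mathbb C\to A^*(I\mathcal Y)\otimes\mathbb C$ is an isomorphism.*

The class $\Theta(T)$ has nonzero constant term on each component, so it is invertible.

## 3. Quotient curves

### 3.1. Quotient graphs

**Construction 3.1.** Let $C$ be a connected nodal curve of arithmetic genus $g$, and let $\Gamma$ be a finite cyclic group of automorphisms of $C$. The quotient $D=C/\Gamma$ is nodal. We call its dual graph the *quotient graph*.

For a vertex $v$, let $D_v$ be the normalization of the corresponding component, and let $g_v$ be its genus. Let $\Gamma_v$ be the stabilizer of a general point of $C$ above $D_v$. The *index* $r_v=|\Gamma/\Gamma_v|$ is the degree of $C\to D$ over this component.

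**Lemma 3.2.** *If $\Gamma$ fixes a smooth point $p\in C$, then $\sum_v r_vg_v\le g$.*

*Proof.* For a character $\theta$ of $\Gamma$, let $V_\theta$ be the set of vertices with $\theta|_{\Gamma_v}=1$. Each vertex $v$ lies in exactly $r_v$ of these sets. So it suffices to prove

$$\dim H^1(C,\mathcal O_C)_\theta\ \ge\sum_{v\in V_\theta}g_v. \tag{3.1}$$

For $\theta=1$, the left side is the arithmetic genus of $D$, and (3.1) is clear.

Let $\theta\ne1$, so that $H^0(C,\mathcal O_C)_\theta=0$. Let $\widetilde C$ be the normalization of $C$, and let $Q=\mathcal O_{\widetilde C}/\mathcal O_C$, a sheaf of length one at each node. The $\theta$-eigensheaf $\mathcal L_v$ of the direct image of $\mathcal O_{\widetilde C}$ on $D_v$ is a line bundle for $v\in V_\theta$, and is zero otherwise. Taking Euler characteristics gives

$$\dim H^1(C,\mathcal O_C)_\theta=\sum_{v\in V_\theta}g_v+\dim H^0(Q)_\theta-\sum_{v\in V_\theta}(1+\deg\mathcal L_v). \tag{3.2}$$

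Multiplication gives an injection $\mathcal L_v^{\otimes|\Gamma|}\to\mathcal O_{D_v}$. It vanishes below each point of $\widetilde C$ whose stabilizer is not contained in $\ker\theta$. Hence $\deg\mathcal L_v\le0$, and in case of equality all stabilizers above $D_v$ lie in $\ker\theta$. Let $V^0\subset V_\theta$ be the set where equality holds. The last sum in (3.2) is at most $|V^0|$.

The vertex carrying the image of $p$ is not in $V^0$. Choose a spanning tree of the quotient graph rooted at this vertex. For $v\in V^0$, take the edge from $v$ to its parent and a node $x\in C$ above it. The stabilizer of $x$ preserves both branches. It therefore lies in $\ker\theta$ and acts trivially on $Q_x$. So the orbit of $x$ contributes one dimension to $H^0(Q)_\theta$.

Different vertices give different edges. Thus $\dim H^0(Q)_\theta\ge|V^0|$, and (3.1) follows. ∎

### 3.2. Maps from a family of nodal curves

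Let $T$ be a smooth proper Deligne–Mumford stack, and let $p:D\to T$ be a family of connected prestable curves with $n\ge1$ markings. The space $\operatorname{Mor}_T(D,E)$ has the relative perfect obstruction theory $(Rp_*\mathcal O_D\otimes T_0E)^\vee$, and hence a virtual class.

Suppose that $D$ is glued along a graph from families $D_v\to T$ of connected prestable curves of genus $g_v$. Let $\operatorname{Mor}_{\mathbf d}$ be the part where the map has degree $d_v$ on $D_v$. Define

$$\mathsf C_D(\gamma_1,\dots,\gamma_n)=\sum_{\mathbf d}\pi_*\Big([\operatorname{Mor}_{\mathbf d}]^{\mathrm{vir}}\cap\prod_i\operatorname{ev}_i^*\gamma_i\Big)\prod_vq_v^{d_v}\ \in H^*(T)[[(q_v)_v]].$$

Each $D_v$ carries $n_v\ge1$ markings and gluing sections. For $g_v\ge1$, let $s_v:T\to\overline{\mathcal M}_{g_v,n_v}$ be the stabilization map.

**Lemma 3.3.** *We have*

$$\mathsf C_D(\gamma_1,\dots,\gamma_n)=\sum\pm\prod_v s_v^*\mathsf C_{g_v}(\gamma^v)(q_v). \tag{3.3}$$

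*The sum runs over the choices of a Künneth term of the diagonal of $E$ for each edge, and $\gamma^v$ lists the classes at the markings and half-edges of $v$. For $g_v=0$, the factor means the integral over $E$ of the product of these classes.*

*If the $\gamma_i$ are homogeneous, each nonzero term has total weight $2g(D)-2+\sum_i\deg\gamma_i$.*

*Proof.* Let $g_v\ge1$. The contraction $c:D_v\to D_v^{\mathrm{st}}$ has trees of rational curves as its nontrivial fibers, and $Rc_*\mathcal O=\mathcal O$. Maps to $E$ factor uniquely through $c$, also in families. Hence $\operatorname{Mor}_T(D_v,E)$, with its evaluation maps and obstruction theory, is the base change along $s_v$ of $\bigsqcup_d\overline{\mathcal M}_{g_v,n_v}(E,d)$. For $g_v=0$ it is $T\times E$, and it is unobstructed.

The space $\operatorname{Mor}_T(D,E)$ is cut out of the fiber product of these spaces by one diagonal for each edge. Relative virtual classes commute with base change and products [BF, Section 7]. By the normalization sequence, gluing corresponds to Gysin pullback along the diagonal [Beh]. This proves (3.3).

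By Theorem 2.2, the factor at $v$ has weight $2g_v-2+\deg\gamma^v$. This is also true for $g_v=0$, where the factor is a constant that vanishes unless $\deg\gamma^v=2$. Each edge contributes total degree $2$. Summing over the vertices gives the stated weight. ∎

### 3.3. Stable maps with an automorphism

**Proposition 3.4.** *Let $\mathcal I$ be a connected component of $I\mathcal M$, and let $\mathcal I_d\subset I\mathcal M_d$ be its preimage. For $\gamma_i\in H^*(E)$, the series*

$$\sum_{d\ge0}\pi_*\Big([\mathcal I_d]^{\mathrm{vir}}\cap\prod_i\operatorname{ev}_i^*\gamma_i\Big)q^d \tag{3.4}$$

*is a finite linear combination, with coefficients in $H^*(\mathcal I)$, of products $f_1(q^{r_1})\cdots f_k(q^{r_k})$. Here $f_j\in\mathrm{QMod}$, $\sum_j r_j\le g$, and the total weight is at most $2g-2+2n$.*

*Proof.* The stack $\mathcal I$ is smooth and proper. It carries a family $C$ of stable curves with an automorphism $\varphi$ of constant order that fixes the markings. In characteristic zero, the quotient $D=C/\langle\varphi\rangle$ is flat and commutes with base change. It is a family of $n$-marked prestable curves of genus at most $g$.

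An object of $\mathcal I_d$ is an object $(C,\varphi)$ of $\mathcal I$ with a degree $d$ map $f:C\to E$ satisfying $f\circ\varphi=f$. Therefore

$$\bigsqcup_d\mathcal I_d=\operatorname{Mor}_{\mathcal I}(D,E). \tag{3.5}$$

The fixed part of $T_{\mathcal M}$ is $T_{\mathcal I}$, and the fixed part of $Rp_*\mathcal O_C$ is $Rp_*\mathcal O_D$. So (3.5) identifies the obstruction theories and the virtual classes.

Choose a smooth connected projective variety $T$ with a generically finite surjection $T\to\mathcal I$. After enlarging its function field, we may assume that all components and all branches at nodes of the geometric generic fiber of $D_T$ are defined over $\mathbb C(T)$. The gluing morphisms between stacks of prestable curves are finite and representable, and $T$ is normal. Hence $D_T$ is glued from families $D_v$ along the quotient graph of the generic fiber.

On the generic fiber, the cycle $[C]$ pushes forward to $\sum_vr_v[D_v]$. By specialization this holds on every fiber. A map of multidegree $\mathbf d$ on $D$ thus has degree $\sum_v r_vd_v$ on $C$. Consequently the pullback of (3.4) to $T$ is

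$$\mathsf C_{D_T}(\gamma_1,\dots,\gamma_n)\big|_{q_v=q^{r_v}}.$$

In (3.3), only vertices with $g_v\ge1$ give nonconstant factors. Their indices sum to at most $g$, by Lemma 3.2 applied to the first marking. Lemma 3.3 bounds the weight. The claim follows because $H^*(\mathcal I,\mathbb C)\to H^*(T,\mathbb C)$ is injective. ∎

## 4. Generating series and quasimodularity

### 4.1. Quasimodularity of quantum K-invariants

**Theorem 4.1.** *Fix $g,n\ge1$ and $\alpha\in K^0(\overline{\mathcal M}_{g,n}\times E^n)$. The series $\sum_{d\ge0}K_d(\alpha)q^d$ is a finite sum of products*

$$f_1(q^{r_1})\cdots f_k(q^{r_k}),\qquad f_j\in\mathrm{QMod},\quad r_1+\dots+r_k\le g,$$

*of total weight at most $2g-2+2n$. In particular, it is quasimodular for $\Gamma_0(\operatorname{lcm}(1,\dots,g))$.*

*Proof.* Apply Theorem 2.5(1) to $\mathcal M_d$. By (2.1), the class $\Theta(T^{\mathrm{vir}})$ is the pullback of the class $\Theta=\Theta(T_{\mathcal M}+\mathcal O-\mathbb E^\vee)$ on $I\mathcal M$. Thus

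$$K_d(\alpha)=\sum_{\mathcal I}\int_{[\mathcal I_d]^{\mathrm{vir}}}\rho^*\big(\widetilde{\operatorname{ch}}(\alpha)\,\Theta\big). \tag{4.1}$$

The sum is over the finitely many components of $I\mathcal M$. The class $\widetilde{\operatorname{ch}}(\alpha)\Theta$ on $\mathcal I\times E^n$ does not depend on $d$. Take its Künneth decomposition and apply Proposition 3.4 to each term. ∎

For a smooth projective variety $Y$, let $\overline{\mathcal M}_{g,n}(Y\times E,(\beta,d))$ parametrize the stable maps whose projections to $Y$ and $E$ have class $\beta$ and degree $d$.

**Corollary 4.2.** *Fix $g,n\geq1$, $\beta\in H_2(Y,\mathbb Z)$, $a_i\in K^0(Y\times E)$ and $k_i\in\mathbb Z$. The conclusion of Theorem 4.1 holds for*

$$\sum_{d\ge0}\chi\Big(\overline{\mathcal M}_{g,n}(Y\times E,(\beta,d)),\ \mathcal O^{\mathrm{vir}}\otimes\bigotimes_iL_i^{k_i}\otimes\operatorname{ev}_i^*a_i\Big)q^d.$$

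*Proof.* Put $\mathcal N=\overline{\mathcal M}_{g,n}(Y,\beta)\times E^n$, and let $s:\mathcal N\to\mathcal M\times E^n$ be the stabilization map. Unstable components of a source curve are rational, so they are contracted in $E$. It follows that

$$\overline{\mathcal M}_{g,n}(Y\times E,(\beta,d))=\mathcal N\times_{\mathcal M\times E^n}\mathcal M_d.$$

Relative to the stack of prestable curves, the obstruction theory is the direct sum of those for $Y$ and $E$.

K-theoretic virtual pullbacks are functorial and commute with proper pushforward [Qu]. Functoriality gives $\mathcal O^{\mathrm{vir}}=\rho^!\mathcal O_{\mathcal N}^{\mathrm{vir}}$. The insertion is the pullback of a class $a$ on $\mathcal N$. Hence the integrand pushes forward to

$$\rho^!\alpha=\mathcal O_{\mathcal M_d}^{\mathrm{vir}}\otimes\rho^*\alpha,\qquad \alpha=s_*(a\otimes\mathcal O_{\mathcal N}^{\mathrm{vir}}).$$

Since $\mathcal M\times E^n$ is smooth with the resolution property, $\alpha$ lies in its $K^0$. It is independent of $d$, so Theorem 4.1 applies. ∎

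**Example 4.3.** Take $n=1$ and $\alpha=\mathcal O\boxtimes\mathcal O_0$, where $\mathcal O_0$ is the skyscraper sheaf at $0\in E$. Let $d\ge1$. In genus one, we count isogenies, so $K_d(\alpha)=\sigma_1(d)$.

In genus two, the stable maps up to translation form a smooth curve. For each $N\mid d$, it contains $\sigma_1(d/N)$ copies of the compactified modular stack of $\Gamma(N)$. See [Kan] for $N\ge2$; the case $N=1$ consists of maps with a contracted elliptic tail. The locus $\operatorname{ev}_1^{-1}(0)$ is the universal curve over this space.

The Hodge bundle is an extension of the modular line bundle $\lambda$ by the trivial bundle spanned by $f^*dz$. Each copy therefore contributes $\chi(\mathcal O-\mathbb E^\vee)=-\chi(\lambda^{-1})$. This vanishes for $N\le2$, since $-1\in\Gamma(N)$ acts nontrivially on $\lambda$. For $N\ge3$, Riemann–Roch gives

$$-\chi(\lambda^{-1})=\frac{N-3}{12}\,N^2\prod_{p\mid N}(1-p^{-2}).$$

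Summing over $N$, we obtain

$$K_d(\alpha)=\frac{\sigma_3(d)-(3d-2)\sigma_1(d)+3\sigma_1(d/2)}{12}.$$

The first values are $0,0,0,1,4,6$. The term $\sigma_1(d/2)$ comes from bielliptic involutions and produces level $2$.

### 4.2. The quasimodular forms which occur

Let $W_{g,n}$ be the rational span of the series in Theorem 4.1.

**Theorem 4.4.** *Fix $n\ge1$.*

1. *If $r_j,h_j\ge1$ and $\sum_jr_jh_j\le g$, then $\prod_jA_{h_j}(q^{r_j})\in W_{g,n}$.*
2. *We have $\sum_{g\ge1}W_{g,n}=\mathcal Q$.*
3. *All elements of $W_{g,n}$ are quasimodular for $\Gamma_0(N)$ if and only if $\operatorname{lcm}(1,\dots,g)$ divides $N$.*

The proof uses the following family of curves.

**Construction 4.5.** Let $T=\prod_j\overline{\mathcal M}_{h_j,1}$. Start with a fixed rational curve $R$ carrying the $n$ markings, and let $\varphi$ act trivially on $R$.

For each $j$, attach a copy of $\mathbb P^1$ to $R$ at its point $0$. At its $r_j$-th roots of unity, attach $r_j$ copies of the universal pointed curve of genus $h_j$. Let $\varphi$ rotate this $\mathbb P^1$ and permute the copies cyclically.

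If $h=g-\sum_j r_jh_j$ is positive, attach to $R$ a fixed smooth genus $h$ double cover of $\mathbb P^1$ at a ramification point. Let $\varphi$ act on it by the covering involution. Stabilizing gives a morphism $u:T\to I\mathcal M$.

*Proof of Theorem 4.4.* (1) By Theorem 2.5(2) and the invertibility of $\Theta$, there is $\alpha_0\in K^0(\mathcal M)\otimes\mathbb C$ with

$$\widetilde{\operatorname{ch}}(\alpha_0)\,\Theta=u_*\prod_j\psi_j^{2h_j-2}.$$

Put $\alpha=\alpha_0\boxtimes\mathcal O_0\boxtimes\mathcal O_{E^{n-1}}$. By the projection formula, the integral (4.1) can be computed after base change to $T$.

As in the proof of Lemma 3.3, stabilization changes neither the invariant maps to $E$ nor their obstruction theory. So we may use the quotient $D$ of the unstabilized family. It is a tree of rational curves with one tail of genus $h_j$ and index $r_j$ for each $j$. Equation (3.3) gives

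$$\sum_dK_d(\alpha)q^d=\int_T\prod_j\mathsf C_{h_j}(\mathrm{pt})(q^{r_j})\,\psi_j^{2h_j-2}=\prod_jA_{h_j}(q^{r_j}).$$

(2) Theorem 4.1 gives one inclusion. The other follows from (1) and (2.2).

(3) Sufficiency is Theorem 4.1. Conversely, (1) shows that $G_2(q^r)\in W_{g,n}$ for all $r\le g$. Write $q=e^{2\pi iz}$, and let $G_2^*(z)=G_2+1/(8\pi\operatorname{Im}z)$ be the modular completion.

If $G_2(q^r)$ is quasimodular for $\Gamma_0(N)$, then $G_2^*(rz)$ is invariant in weight two under $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$. So $G_2^*$ is invariant under $\left(\begin{smallmatrix}1&0\\N/r&1\end{smallmatrix}\right)$. The stabilizer of $G_2^*$ is a proper closed subgroup of $\mathrm{SL}_2(\mathbb R)$ containing $\mathrm{SL}_2(\mathbb Z)$, and $\mathrm{SL}_2(\mathbb Z)$ is maximal among such subgroups. Hence $r\mid N$. ∎

**Example 4.6.** The space $W_{6,1}$ contains $G_2(q)G_2(q^5)$. Up to Eisenstein series and their derivatives, this is a nonzero multiple of the newform $\eta(z)^4\eta(5z)^4$ [LW]. Thus quantum K-invariants involve cusp forms which do not come from level one.

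## 5. Hurwitz spaces

### 5.1. Generating series of $\chi_y$-genera

**Definition 5.1.** Fix $g\geq2$ and nonempty partitions $\mu^1,\dots,\mu^b$ with all parts at least $2$, such that

$$\sum_i\big(|\mu^i|-\ell(\mu^i)\big)=2g-2.$$

Let $S\subset S_b$ be any subgroup preserving this tuple, and put

$$U=\Big\{(x_1,\dots,x_b)\in E^b:\ x_i\ne x_j\text{ for }i\ne j,\ \ \sum_i x_i=0\Big\}\Big/S.$$

The *Hurwitz space* $H_d\to U$ is the finite étale cover whose fiber consists of the isomorphism classes of connected degree $d$ covers of $E$ with profile $(\mu^i,1,\dots,1)$ over $x_i$ and no other ramification.

For $\mu^i=(2)$ and $S=S_b$, this is the space of simply branched covers with branch divisor in the linear system $|b\cdot0|$. In all cases $\sum_i|\mu^i|\le4g-4$.

The $\chi_y$-genus of a variety $H$ is

$$\chi_y(H)=\sum_{i,p}(-1)^{i-p}\dim\operatorname{Gr}_F^pH_c^i(H,\mathbb C)\,y^p.$$

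At $y=-1$ it is the topological Euler characteristic.

**Theorem 5.2.** *We have $\sum_{d\ge1}\chi_y(H_d)\,q^d\in\mathcal Q_{4g-4}[y]$.*

**Corollary 5.3.** *Let $\overline H_d$ be any smooth projective compactification of $H_d$. Then $\sum_{d\geq1}\chi(\overline H_d,\mathcal O)\,q^d\in\mathcal Q_{4g-4}$.*

*Proof.* By birational invariance, we may assume that the boundary has normal crossings. The coefficient of $y^{b-1}$ in $\chi_y(H_d)$ is then $\chi(\omega_{\overline H_d})=(-1)^{b-1}\chi(\mathcal O_{\overline H_d})$. ∎

### 5.2. Local braids and their fixed points

**Definition 5.4.** Fix a point of $U$. Let $\Delta=\Delta_1\sqcup\dots\sqcup\Delta_k$ be a disjoint union of closed discs in $E$ whose interior contains all the $x_i$. A *local braid* is a homeomorphism $\tau$ of $E$, supported in the interior of $\Delta$, which permutes the $x_i$ by an element of $S$.

We write $\operatorname{Fix}_d(\tau)$ for the number of classes $[f]$ in the fiber of $H_d$ with $[\tau\circ f]=[f]$.

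**Lemma 5.5.** *There are finitely many local braids $\tau_j$ and polynomials $c_j\in\mathbb C[y]$, independent of $d$, such that*

$$\chi_y(H_d)=\sum_jc_j(y)\operatorname{Fix}_d(\tau_j).$$

*Proof.* Choose a smooth projective compactification $\overline U$ with simple normal crossing boundary and a morphism to $E^b/S$. Along a loop close to a boundary point, the branch points stay in small disjoint discs. By isotopy extension, every element of a local fundamental group thus acts through a local braid.

We claim that the monodromy of $H_d$ around each boundary component has order dividing $M=|S|\cdot(4g-4)!$. Represent the loop on an algebraic curve transverse to the component. Its $|S|$-th power lifts to the ordered configuration space, where it encircles a point of the Fulton–MacPherson compactification [FM]. It therefore acts as a product of commuting Dehn twists about boundaries of discs in $E$.

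Such a twist conjugates the local monodromies inside the disc by their product. This product moves at most $\sum_i|\mu^i|\le4g-4$ sheets, so its order divides $(4g-4)!$. The claim follows.

Let $\mathcal U$ be obtained from $\overline U$ by taking the $M$-th root stack along each boundary component, and let $\mathcal B$ be its reduced boundary. By Abhyankar's lemma, every $H_d\to U$ extends to a representable finite étale cover $\varpi_d:\mathcal H_d\to\mathcal U$. On a smooth orbifold compactification, the logarithmic de Rham complex computes the Hodge filtration [Ste, Section 1]. With Poincaré and Serre duality, this gives

$$\chi_y(H_d)=\sum_py^p\,\chi\big(\mathcal U,\ \Omega^p_{\mathcal U}(\log\mathcal B)(-\mathcal B)\otimes\varpi_{d*}\mathcal O\big).$$

Apply Theorem 2.5(1) to the smooth stack $\mathcal U$. Only the factor $\widetilde{\operatorname{ch}}(\varpi_{d*}\mathcal O)$ depends on $d$. The bundle $\varpi_{d*}\mathcal O$ is the flat bundle of a permutation representation. Its eigenbundles on $I\mathcal U$ are flat as well, so their Chern characters equal their ranks.

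On each component of $I\mathcal U$, this factor is therefore a constant: the number of fixed points of the corresponding stabilizer element on the fiber. That element comes from a local fundamental group, so it acts as a local braid $\tau_j$. ∎

### 5.3. Cores, exteriors and the proof of Theorem 5.2

Fix discs $\Delta_1,\dots,\Delta_k$ as above, and let $E^\circ=E\setminus\operatorname{int}\Delta$.

**Definition 5.6.** Let $P\to\partial\Delta$ be a nonempty finite covering, whose degree may vary and may be zero on some circles. Let $a_0$ be an automorphism of this covering. An *exterior* for $(P,a_0)$ consists of a finite unramified cover $Z\to E^\circ$, a deck transformation $a$, and an embedding $P\hookrightarrow\partial Z$ over $\partial\Delta$, such that:

- $a$ restricts to $a_0$;
- every circle of $\partial Z\setminus P$ has degree one;
- every component of $Z$ meets $P$.

By the last condition, exteriors have no nontrivial automorphisms. The components of $Z$ define a partition $\Pi$ of the set of circles of $P$. Let $\mathsf E_{P,a_0,\Pi}(q)$ count the exteriors with partition $\Pi$, each with weight $q^{\deg Z}$.

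**Lemma 5.7.** *If all fibers of $P$ have at most $m_0$ points, then $\mathsf E_{P,a_0,\Pi}\in\mathcal Q_{m_0}$.*

*Proof.* *Step 1: connected exteriors with $a_0=\mathrm{id}$.* Here $a=\mathrm{id}$. Let $\nu^j$ list the degrees at least $2$ of the circles of $P$ over $\partial\Delta_j$, and let $e_j$ be the number of circles of degree one.

Capping off the boundary circles turns $Z$ into a cover counted by $N_d(\nu)$. Its automorphism group acts freely on the embeddings of $P$. So the number of exteriors of degree $d$ is

$$N_d(\nu)\cdot\prod_j\Big(|\mathrm{Aut}\,\nu^j|\ \prod_i\nu^j_i\ \prod_{s=0}^{e_j-1}\big(d-|\nu^j|-s\big)\Big).$$

The second factor is a polynomial in $d$. If some $\nu^j$ is nonempty, the series lies in $\mathrm{QMod}$ by Theorem 2.3 and stability under $q\,d/dq$. Otherwise the polynomial is divisible by $d$, because $P$ is nonempty. Since $N_d(\nu)=\sigma_1(d)/d$, the series again lies in $\mathrm{QMod}$.

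*Step 2: connected exteriors in general.* The group $\langle a\rangle$ acts freely on the connected cover $Z$. Hence there are no exteriors unless $\langle a_0\rangle$ acts freely on $P$. In that case $a$ and $a_0$ have the same order $m$.

The quotient $Z'=Z/\langle a\rangle$ is a connected exterior for $(P',\mathrm{id})$, where $P'=P/\langle a_0\rangle$. Fill the circles of $\partial Z'\setminus P'$ with discs, and call the resulting surface $\Sigma$. Its boundary is $P'$. If $d'=\deg Z'$, then

$$\chi(\Sigma)=-kd'+\sum_j\big(d'-\deg P'|_{\partial\Delta_j}\big)=-\sum_j\deg P'|_{\partial\Delta_j}.$$

So the oriented homeomorphism type of $\Sigma$ relative to $P'$ does not depend on $Z'$.

To recover $Z$ from $Z'$ is to choose a connected principal $\mathbb Z/m$-bundle on $\Sigma$, identified with $P$ over the boundary. The number $c$ of such choices is finite and independent of $Z'$. The series is therefore $c\,f(q^m)$, where $f\in\mathrm{QMod}$ is the series of Step 1 for $P'$.

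*Step 3: arbitrary $\Pi$.* The series vanishes unless $a_0$ permutes the blocks of $\Pi$. If it does, the series is a product over the orbits of blocks.

Consider an orbit of length $l$, and let $P_0$ be the union of the circles in one of its blocks. Restriction to the component meeting $P_0$ is a bijection onto the connected exteriors for $(P_0,a_0^l)$. The inverse takes $l$ copies, which $a$ permutes cyclically with the given return map. This multiplies the degree by $l$.

By Step 2, the orbit contributes a multiple of $f(q^{lm})$. If this is nonzero, then $lm$ is the size of an $a_0$-orbit in a fiber of $P$, so $lm\le m_0$. ∎

**Proposition 5.8.** *For every local braid $\tau$, we have $\sum_{d\ge1}\operatorname{Fix}_d(\tau)q^d\in\mathcal Q_{4g-4}$.*

*Proof.* The class of $f:X\to E$ is fixed by $\tau$ exactly when $\tau$ has a *lift*, that is, a homeomorphism $\iota$ of $X$ with $f\iota=\tau f$. The lifts then form a torsor under $\operatorname{Aut}(f)$. Hence

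$$\operatorname{Fix}_d(\tau)=\sum_{[(X,\iota)]}\frac1{|\operatorname{Aut}(X,\iota)|}. \tag{5.1}$$

Define the *core* $K$ of $(X,\iota)$ to be the union of the components of $f^{-1}(\Delta)$ of degree at least two, together with the restriction $\iota_K$ of $\iota$. It contains all ramification points.

By Riemann–Hurwitz, a component of degree $\delta\ge2$ carries ramification at least $\delta-1\ge\delta/2$. The degrees of the components of $K$ thus sum to at most $4g-4$. In particular, only finitely many cores occur up to isomorphism as $d$ varies.

Fix a core, and put $P=\partial K$ and $a_0=\iota_K|_P$. Given $(X,\iota)$ with an identification of its core with $(K,\iota_K)$, the surface $f^{-1}(E^\circ)$ is an exterior for $(P,a_0)$.

Conversely, given an exterior, glue in $K$ along $P$ and degree one discs along the remaining circles. The maps $a$ and $\iota_K$ extend uniquely over these discs to a lift of $\tau$. The resulting surface is connected exactly when $\Pi$ and the components of $K$ together connect all circles of $P$. This condition depends only on $K$ and $\Pi$.

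The two constructions are inverse to each other, so (5.1) gives

$$\sum_d\operatorname{Fix}_d(\tau)q^d=\sum_{[(K,\iota_K)]}\frac1{|\operatorname{Aut}(K,\iota_K)|}\sum_\Pi\mathsf E_{P,a_0,\Pi}(q),$$

where $\Pi$ runs over the partitions satisfying this condition. Both sums are finite, and each term lies in $\mathcal Q_{4g-4}$ by Lemma 5.7. ∎

*Proof of Theorem 5.2.* Combine Lemma 5.5 with Proposition 5.8. ∎

**Example 5.9.** Let $\mu^1=\mu^2=(2)$ and $S=1$, so that $U=E\setminus E[2]$. The twist around a puncture acts nontrivially only when the two transpositions multiply to a $3$-cycle. There is one orbit of length three for each cover with a single ramification point of index three.

Such covers have no nontrivial automorphisms, and their number is $\frac38\big(\sigma_3(d)-(2d-1)\sigma_1(d)\big)$, see [EMS]. Riemann–Hurwitz over the four punctures gives

$$\chi(\overline H_d,\mathcal O)=-\frac32\big(\sigma_3(d)-(2d-1)\sigma_1(d)\big),$$

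in agreement with Corollary 5.3.

## References

- [Beh] K. Behrend, Gromov–Witten invariants in algebraic geometry, *Invent. Math.* 127 (1997).
- [BF] K. Behrend and B. Fantechi, The intrinsic normal cone, *Invent. Math.* 128 (1997).
- [CHL] Y.-C. Chou, L. Herr and Y.-P. Lee, Higher genus quantum K-theory, arXiv:2305.10137.
- [Dij] R. Dijkgraaf, Mirror symmetry and elliptic curves, in *The moduli space of curves*, Progr. Math. 129 (1995).
- [Edi] D. Edidin, Riemann–Roch for Deligne–Mumford stacks, in *A celebration of algebraic geometry*, Clay Math. Proc. 18 (2013).
- [EMS] A. Eskin, H. Masur and M. Schmoll, Billiards in rectangles with barriers, *Duke Math. J.* 118 (2003).
- [EO] A. Eskin and A. Okounkov, Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials, *Invent. Math.* 145 (2001).
- [FM] W. Fulton and R. MacPherson, A compactification of configuration spaces, *Ann. of Math.* 139 (1994).
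- [Giv] A. Givental, Permutation-equivariant quantum K-theory IX. Quantum Hirzebruch–Riemann–Roch in all genera, arXiv:1709.03180.
- [GM] E. Goujard and M. Möller, Counting Feynman-like graphs: quasimodularity and Siegel–Veech weight, *J. Eur. Math. Soc.* 22 (2020).
- [GT] A. Givental and V. Tonita, The Hirzebruch–Riemann–Roch theorem in true genus-0 quantum K-theory, in *Symplectic, Poisson, and noncommutative geometry*, MSRI Publ. 62 (2014).
- [Kan] E. Kani, Hurwitz spaces of genus 2 covers of an elliptic curve, *Collect. Math.* 54 (2003).
- [Kaw] T. Kawasaki, The Riemann–Roch theorem for complex V-manifolds, *Osaka J. Math.* 16 (1979).
- [KZ] M. Kaneko and D. Zagier, A generalized Jacobi theta function and quasimodular forms, in *The moduli space of curves*, Progr. Math. 129 (1995).
- [Lee] Y.-P. Lee, Quantum K-theory, I: Foundations, *Duke Math. J.* 121 (2004).
- [LQ] Y.-P. Lee and F. Qu, Euler characteristics of universal cotangent line bundles on $\overline{\mathcal M}_{1,n}$, *Proc. Amer. Math. Soc.* 142 (2014).
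- [LW] M. Lemire and K. S. Williams, Evaluation of two convolution sums involving the sum of divisors function, *Bull. Austral. Math. Soc.* 73 (2006).
- [Med] A. Mednykh, Counting conjugacy classes of subgroups in a finitely generated group, *J. Algebra* 320 (2008).
- [Ob] G. Oberdieck, Gromov–Witten theory of abelian varieties in families and modular forms, arXiv:2608.16737.
- [OPa] A. Okounkov and R. Pandharipande, Gromov–Witten theory, Hurwitz theory, and completed cycles, *Ann. of Math.* 163 (2006).
- [OPi1] G. Oberdieck and A. Pixton, Holomorphic anomaly equations and the Igusa cusp form conjecture, *Invent. Math.* 213 (2018).
- [OPi2] G. Oberdieck and A. Pixton, Gromov–Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations, *Geom. Topol.* 23 (2019).
- [Qu] F. Qu, Virtual pullbacks in K-theory, *Ann. Inst. Fourier* 68 (2018).
- [Ste] J. Steenbrink, Mixed Hodge structure on the vanishing cohomology, in *Real and complex singularities (Oslo, 1976)* (1977).
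- [Toë] B. Toën, Théorèmes de Riemann–Roch pour les champs de Deligne–Mumford, *K-Theory* 18 (1999).
- [Ton] V. Tonita, A virtual Kawasaki–Riemann–Roch formula, *Pacific J. Math.* 268 (2014).
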